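\documentclass[11pt, reqno]{amsart}

\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{result}[definition]{Result}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{example}[definition]{Example}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\bdy}{\partial}
\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\smoo}{\mathcal{C}}
\newcommand{\Nr}{\mathcal{N}}
\newcommand{\Dbar}{\overline{D}}
\newcommand{\lrarw}{\longrightarrow}
\newcommand{\re}{\operatorname{Re}}

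\begin{document}

\title[Sharp extension theorems for proper holomorphic maps]{On sharp conditions for the continuous extension \\
of proper holomorphic maps of positive codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bharali and Masanta showed that a proper holomorphic map $F: D\lrarw \Omega$, where $D\subset\C^m$ and
$\Omega\subset\C^n$ are suitable domains and $m<n$, extends continuously to $\Dbar$ if $\|F'\|^2\in L^p(D)$ for
some $p>m$. We prove: $(i)$~that H{\"o}lder extension holds, for larger classes of domains, as soon as the volume
density of $F$ is in $L^p$ for some $p>1$, and $(ii)$~that on every smoothly bounded strongly pseudoconvex domain
the critical exponent for $\|F'\|^2$ is $(m+1)/2$. In both results, extension fails at the critical exponent. The
counterexamples come from a Nash-type iteration. This iteration also yields, for every $k$ and every $m\geq 2$,
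non-rational proper holomorphic maps from $\B^m$ to a higher-dimensional ball that are of class $\smoo^k$ up to
the boundary.
\end{abstract}

\maketitle

\section{Introduction and statement of results}\label{S:intro}
The subject of this paper is the boundary behaviour of a proper holomorphic map $F: D\lrarw\Omega$ between
bounded domains $D\subset\C^m$ and $\Omega\subset\C^n$, $m<n$. Our results are of two kinds:
\begin{itemize}[leftmargin=25pt]
  \item[(1)] Integrability conditions on $F'$, with the best possible exponents, under which $F$ extends
  continuously to $\Dbar$.
  \item[(2)] A construction of proper holomorphic maps into balls that controls any prescribed finite number of
  derivatives up to $\bdy D$.
\end{itemize}
It is the construction in (2) that shows the exponents in (1) to be the best possible. We shall measure $F'$ both
by its operator norm $\|F'\|$ and by the \emph{volume density}
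\[
  J_F(z) := \det\big(F'(z)^*F'(z)\big),
\]
which is the sum of the squared moduli of the $m\times m$ minors of $F'(z)$. Note that $J_F\leq \|F'\|^{2m}$, and
that $\int_D J_F$ is the volume of $F(D)$, counted with multiplicity.

\subsection{Sharp extension theorems}
Forstneri{\v c} \cite{Fo86} showed that a proper holomorphic embedding of one ball into another may have no
continuous extension to the closed ball. Some hypothesis on $F$ is therefore unavoidable. Our starting point is
the following result; see Section~\ref{SS:notation} for the terminology.

\begin{result}[paraphrasing {\cite[Theorems~1.5 and~1.6]{BM}} by Bharali--Masanta]\label{R:BM}
Let $D\subset\C^m$ and $\Omega\subset\C^n$, $m<n$, be strongly hyperconvex Lipschitz domains with Lipschitz
boundaries, $\Omega$ being regular. $($Bounded strongly pseudoconvex domains qualify.$)$ A proper holomorphic map
$F: D\lrarw\Omega$ extends continuously to $\Dbar$ provided that $\|F'\|^2\in L^p(D)$ for some $p>m$.
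\end{result}

The range $p>m$ is precisely the one covered by Morrey's embedding theorem, for which neither holomorphicity nor
properness matters. One would like to know how much further these two properties allow one to go. For our first
answer, we need a definition.

\begin{definition}
A \emph{H{\"o}lder barrier} for a bounded domain $\Omega\subset\C^n$ is a H{\"o}lder-continuous function
$b:\overline\Omega\lrarw\R$ such that $b|_{\bdy\Omega}=0$ and $b-\|\cdot\|^2$ is plurisubharmonic on $\Omega$.
\end{definition}

Every strongly hyperconvex Lipschitz domain, regular or not, has a H{\"o}lder barrier: a multiple of its
defining function.

\begin{theorem}\label{T:ext}
Let $D\subset\C^m$ be a bounded domain with Lipschitz boundary and let $\Omega\subset\C^n$, $m\leq n$, be a
bounded domain that has a H{\"o}lder barrier. Let $F: D\lrarw\Omega$ be a proper holomorphic map such that
$J_F\in L^p(D)$ for some $p>1$. Then $F$ extends to a H{\"o}lder-continuous map
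$(\Dbar,\bdy D)\lrarw(\overline\Omega,\bdy\Omega)$.
\end{theorem}

Since $J_F\leq\|F'\|^{2m}$, this theorem contains Result~\ref{R:BM}; see also Example~\ref{Eg:weaker}. The idea
of estimating $b\circ F$ through its Monge--Amp{\`e}re measure is taken from \cite{BM}. We regularise $b$ and
compare with a subsolution instead of solving a Dirichlet problem on $D$, and this removes most of the hypotheses
on the two domains.
\smallskip

Our main theorem identifies the critical exponent for strongly pseudoconvex domains, and settles what happens
at that exponent on the finer scale of the Lorentz spaces $L^{a,\beta}$.

\begin{theorem}\label{T:sharp}
Let $D\subset\C^m$, $m\geq 2$, be a bounded domain.
\begin{itemize}[leftmargin=25pt]
  \item[$(a)$] Suppose $\bdy D$ is of class $\smoo^2$. Every holomorphic map $F: D\lrarw\C^n$ with
  $\|F'\|\in L^{m+1,1}(D)$ extends continuously to $\Dbar$. If $\|F'\|^2\in L^p(D)$ with $(m+1)/2<p<\infty$,
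  then $F$ has an extension that is H{\"o}lder continuous with exponent $1-(m+1)/(2p)$.
  \item[$(b)$] Suppose $D$ is strongly pseudoconvex with $\smoo^\infty$-smooth boundary. Let $\xi\in\bdy D$ and
  let $k$ be a positive integer. Then there exist $n>m$ and a proper holomorphic embedding $F: D\lrarw\B^n$
  such that:
  \begin{itemize}
    \item[$(i)$] $F$ extends as a map of class $\smoo^k$ to $\Dbar\setminus\{\xi\}$;
    \item[$(ii)$] $F$ has no limit along any curve in $D$ that tends to $\xi$;
    \item[$(iii)$] $J_F\in L^1(D)$, and $\|F'\|\in L^{m+1,\beta}(D)$ for every $\beta>1$. In particular,
    $\|F'\|^2\in L^{(m+1)/2}(D)$.
  \end{itemize}
\end{itemize}
\end{theorem}

Thus, for strongly pseudoconvex domains, the condition $p>m$ in Result~\ref{R:BM} can be relaxed to $p>(m+1)/2$
and \textbf{no further}. Likewise, Theorem~\ref{T:ext} is false for $p=1$. We shall also deduce that, when
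$\bdy D$ may have a conical point, Result~\ref{R:BM} is false for $p=m$; see Example~\ref{Eg:cone}.

\begin{remark}
Part~$(a)$ is an embedding theorem of a classical type (compare \cite{Be}); its proof is short and does not use
properness. The substance of Theorem~\ref{T:sharp} is part~$(b)$, according to which properness does not lower
the exponent. The dimension $n$ in part~$(b)$ is large and depends on $D$, $\xi$ and $k$. We do not know whether
a smaller exponent suffices when $n-m$ is small.
\end{remark}

\subsection{Proper maps with finite boundary regularity}
The maps in Theorem~\ref{T:sharp}-$(b)$ have the form $(f,G)$, where $f$ is explicit and $\|G\|^2=1-\|f\|^2$ on
$\bdy D\setminus\{\xi\}$. L{\o}w \cite{Lo} and Forstneri{\v c} \cite{Fo86} showed how to complete a given map to
a proper map into a ball. The maps in \cite{Lo}, as well as those of Dor \cite{Do} in codimension one, can be
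taken continuous up to the boundary, but these works do not give the bounds on derivatives that we need.
Catlin--D'Angelo \cite{CD} proved that a polynomial that is positive on the unit sphere agrees there with
$\|G\|^2$ for a holomorphic polynomial map $G$, the number of whose components depends on the polynomial. For
smooth data, our construction gives the following.

\begin{theorem}\label{T:Ck}
Let $D\subset\C^m$, $m\geq2$, be a bounded strongly pseudoconvex domain with $\smoo^\infty$-smooth boundary, and
let $k$ be a positive integer. There exists an integer $N=N(D,k)$ such that, for every positive function
$\phi\in\smoo^\infty(\bdy D)$, there is a map $G\in\smoo^k(\Dbar;\C^N)$, holomorphic on $D$, with
$\|G\|^2=\phi$ on $\bdy D$.
\end{theorem}

This has a bearing on the rigidity of maps between balls, where the basic result is:

\begin{result}[Forstneri{\v c}, {\cite[Theorem~1.4]{Fo89}}]\label{R:rational}
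Let $2\leq m<n$. A proper holomorphic map $\B^m\lrarw\B^n$ that is of class $\smoo^{n-m+1}$ on
$\overline{\B^m}$ is rational.
\end{result}

It is a well-known question whether $n-m+1$ can be replaced by a number that is independent of the codimension.
Huang \cite{Hu} showed that $\smoo^2$ suffices if $n<2m-1$, and Huang--Ji--Xu \cite{HJX} showed that $\smoo^3$
suffices if $n<m(m+1)/2$. For maps with sufficiently many symmetries, a H{\"o}lder exponent greater than $1/2$ is
enough \cite{HPS}. In arbitrary codimension, recent work such as \cite{HYY} still assumes
$\smoo^{n-m+1}$-regularity. Part~$(b)$ below answers the question in the negative. We know of no earlier
example of this kind, even for $k=1$.

\begin{corollary}\label{C:nonrational}
Let $m\geq 2$ and $k\geq 1$.
\begin{itemize}[leftmargin=25pt]
  \item[$(a)$] Every bounded strongly pseudoconvex domain $D\subset\C^m$ with $\smoo^\infty$-smooth boundary
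  has a proper holomorphic embedding into some ball that extends to a $\smoo^k$ embedding of $\Dbar$.
  \item[$(b)$] For some $n=n(m,k)$, there is a proper holomorphic embedding $\B^m\lrarw\B^n$ that is of class
  $\smoo^k$ on $\overline{\B^m}$ and is \textbf{not} rational.
\end{itemize}
\end{corollary}

By Result~\ref{R:rational}, $n(m,k)\geq m+k$. So, the target dimension has to grow with $k$.
\smallskip

Let us describe the construction and its sources. As in \cite{Lo, Fo86}, we repeatedly add sums of peak
functions in directions that are nearly orthogonal to the map already built. As in Nash's construction of
isometric embeddings \cite{Na} and its refinement by K{\"a}ll{\'e}n \cite{Ka}, each correction lives at a finer
scale than the preceding one, and the regularity of the limit depends on how fast the defect decays. The
non-isotropic calculus we use is modelled on that of Folland--Stein \cite{FS}. The new point is that refining
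the scale by a factor $L$ can reduce the defect by \textbf{any prescribed power} of $L$. To achieve this, we
choose the directions orthogonal to a high-order jet of the current map, and we find the amplitudes by inverting
an approximate identity to high order. This is carried out in Section~\ref{SS:essential}.

\section{Two examples}\label{S:examples}
The examples below complement Theorems~\ref{T:ext} and~\ref{T:sharp}; they are not used in the proofs. We precede
them with our conventions.

\subsection{Basic notation}\label{SS:notation}
\begin{itemize}[leftmargin=25pt]
  \item[(1)] $\|\cdot\|$ and $\langle\cdot\,,\cdot\rangle$ are the Euclidean norm and the Hermitian inner
  product, $\B^n$ is the unit ball of $\C^n$, and $\delta_D(z):={\rm dist}(z,\bdy D)$.
  \item[(2)] $X\lesssim Y$ means that $X\leq CY$ for a constant $C$, and $X\asymp Y$ means that
  $X\lesssim Y\lesssim X$.
  \item[(3)] $\partial\rho(z)v:=\sum_j(\partial\rho/\partial z_j)(z)v_j$ and $\omega_m:=dd^c\|z\|^2$ on $\C^m$.
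  Thus $(F^*\omega_n)^m=J_F\,\omega_m^m$.
  \item[(4)] $\ell(t):=\log(e+1/t)$ for $t>0$.
  \item[(5)] $g^*$ is the decreasing rearrangement of a function $g\geq0$, and $g\in L^{a,\beta}$ means that
  $\int_0^\infty(t^{1/a}g^*(t))^\beta\,dt/t<\infty$. Recall that $L^{a,a}=L^a$.
  \item[(6)] A domain has \emph{Lipschitz boundary} if, near each boundary point and after a rotation, it is the
  region above the graph of a Lipschitz function.
  \item[(7)] A bounded domain $\Omega\subset\C^n$ is \emph{strongly hyperconvex Lipschitz} \cite{Ch} if some
  Lipschitz plurisubharmonic function $\rho$, defined near $\overline\Omega$, has zero set $\bdy\Omega$ and
  satisfies $\rho<0$ and $dd^c\rho\geq c\,\omega_n$ on $\Omega$, where $c>0$. It is \emph{regular} \cite{BM} if,
  in addition, $dd^c\rho$ has bounded coefficients on $\Omega$.
\end{itemize}

\subsection{Examples}
\begin{example}\label{Eg:weaker}
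For each $m\geq2$, a map to which Theorem~\ref{T:ext} applies although $\|F'\|^2\notin L^m$.
\end{example}

\noindent For $x\in\B^{m+1}$, let $g(x):=(1-x_1)^{1/4}$ and $\Theta(x):=x+(0,\dots,0,g(x))$. Then $\Theta$ is a
biholomorphism onto a bounded domain $\Omega$, and $\Theta$ and $\Theta^{-1}$ are H{\"o}lder continuous. Write
$t:=1-\|x\|^2$. We have $t\leq2|1-x_1|$ and $|v_1|\leq|\langle v,x\rangle|+(2|1-x_1|)^{1/2}\|v\|$. Hence
\[
  \|\Theta'(x)v\|^2\lesssim t^{-1/2}\|v\|^2+t^{-3/2}|\langle v,x\rangle|^2 .
\]
The Levi form of $-t^{1/4}$ is $\frac14t^{-3/4}\|v\|^2+\frac3{16}t^{-7/4}|\langle v,x\rangle|^2$. So, a large
multiple of $-t^{1/4}\circ\Theta^{-1}$ is a H{\"o}lder barrier for $\Omega$. The map $F(z):=\Theta(z,0)$ is
proper from $\B^m$ to $\Omega$, and $J_F=\|F'\|^2=1+\frac1{16}|1-z_1|^{-3/2}$. This function is in $L^p(\B^m)$
exactly when $p<2(m+1)/3$, and $1<2(m+1)/3\leq m$. \hfill$\blacktriangleleft$

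\begin{example}\label{Eg:cone}
For each $m\geq2$, a strongly hyperconvex Lipschitz domain $D_*\subset\C^m$ with Lipschitz boundary and a proper
holomorphic embedding $F_*: D_*\lrarw\B^n$ that satisfies $\|F_*'\|^2\in L^m(D_*)$ but has no continuous
extension to $\overline{D_*}$.
\end{example}

\noindent The domain is a variant of one in \cite[Section~2]{BM}. Write $z=(z',z_m)$ and $z_m=x+iy$. Define
$\Psi(z):=(1-z_m^2,z)\in\C^{m+1}$ and
\[
  \rho_*(z):=\|\Psi(z)\|^2-1+2\big(\max\{-x,0\}\big)^2=\|z'\|^2+3y^2-x|x|+|z_m|^4 .
\]
Let $D_*:=\{\rho_*<0\}$. The function $\rho_*$ is locally Lipschitz and $\rho_*-\|z\|^2$ is plurisubharmonic.
The set $D_*$ is bounded, lies in the convex cone $\{x>(\|z'\|^2+3y^2)^{1/2}\}$, and meets each ray of this cone
in an interval with endpoint $0$. So, $D_*$ is connected and $0\in\bdy D_*$. At any zero $z\neq0$ of $\rho_*$, we
have $x>0$ and $\frac{d}{dt}\rho_*(tz)|_{t=1}=2|z_m|^4>0$. Hence $\bdy D_*=\{\rho_*=0\}$, and this set is smooth
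away from $0$. Near $0$, by the Implicit Function Theorem, $D_*=\{x>\sqrt{\gamma(z',y)}\}$, where $\gamma$ is
smooth and $\gamma=\|z'\|^2+3y^2+O(\|(z',y)\|^4)$. As $\|\nabla\gamma\|\lesssim\sqrt\gamma$, the function
$\sqrt\gamma$ is Lipschitz. Thus $D_*$ has the stated properties.

Let $F:\B^{m+1}\lrarw\B^n$ be the map constructed in the proof of Theorem~\ref{T:sharp}-$(b)$ with
$\xi=(1,0,\dots,0)$. For the ball, the estimate \eqref{E:main-est} in that proof reads
\[
  \|F'(\zeta)v\|\lesssim\frac1{\ell(|1-\zeta_1|)}
  \left(\frac{\|v\|}{|1-\zeta_1|^{1/2}}+\frac{|\langle v,\zeta\rangle|}{|1-\zeta_1|}\right).
\]
As $\Psi: D_*\lrarw\B^{m+1}$ is a proper embedding, so is $F_*:=F\circ\Psi$. On $D_*$ we have
$|1-\Psi_1(z)|=|z_m|^2\asymp\|z\|^2$ and $|\langle\Psi'(z)v,\Psi(z)\rangle|\lesssim\|z\|\|v\|$. Therefore
$\|F_*'(z)\|\lesssim1/\big(\|z\|\,\ell(\|z\|)\big)$, whence $\|F_*'\|\in L^{2m}(D_*)$. By property~$(ii)$ of
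$F$, $F_*(0,\dots,0,t)$ has no limit as $t\to0^+$. \hfill$\blacktriangleleft$

\section{Analytical preliminaries}\label{S:ana}

\subsection{Results from pluripotential theory}
The following three results are needed only for Theorem~\ref{T:ext}.

\begin{result}[Bedford--Taylor, \cite{BT}]\label{R:comparison}
Let $u,v$ be bounded plurisubharmonic functions on a bounded open set $U\subset\C^m$. If
$(dd^cu)^m\leq(dd^cv)^m$ on $U$ and $\liminf_{z\to\bdy U}(u-v)(z)\geq0$, then $u\geq v$ on $U$.
\end{result}

\begin{result}[Ko{\l}odziej, \cite{Ko96, Ko98}]\label{R:kolodziej}
Let $B\subset\C^m$ be a ball and let $p>1$. For each non-negative $g\in L^p(B)$ there is a plurisubharmonic
function $v\in\smoo(\overline B)$ with $v|_{\bdy B}=0$, $(dd^cv)^m=g\,\omega_m^m$ and
$\sup|v|\leq C\|g\|_{L^p}^{1/m}$, where $C$ depends only on $B$ and $p$.
\end{result}

\begin{result}[Harrington, \cite{Ha}]\label{R:harrington}
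On a bounded pseudoconvex domain $D\subset\C^m$ with Lipschitz boundary, there is a plurisubharmonic function
$\lambda$ such that $-\lambda\asymp\delta_D^{\,\eta}$ for some $\eta\in(0,1)$.
\end{result}

\subsection{A Hardy--Littlewood-type lemma}
The next lemma is standard. We recall the argument.

\begin{lemma}\label{L:HL}
Let $D\subset\C^m$ be a bounded domain with Lipschitz boundary and let $F: D\lrarw\C^n$ be holomorphic. Suppose
$\|F'(z)\|\leq\mu(\delta_D(z))$ for $z$ near $\bdy D$, where $\mu$ is non-increasing and integrable near $0$.
Then $F$ extends continuously to $\Dbar$. If $\mu(t)=Ct^{\alpha-1}$ with $0<\alpha<1$, then the extension is
H{\"o}lder continuous with exponent $\alpha$.
\end{lemma}

\begin{proof}
Near a given boundary point, there exist a unit vector $v$ and $c>0$ such that $z+xv\in D$ and
$\delta_D(z+xv)\geq cx$ for $z\in D$ and small $x>0$. Let $z,z'\in D$ be close to that point and let
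$t:=\|z-z'\|$. Integrating along the polygon with vertices $z$, $z+(2t/c)v$, $z'+(2t/c)v$, $z'$, we get
\[
  \|F(z)-F(z')\|\leq2\int_0^{2t/c}\mu(cx)\,dx+t\mu(t)\lesssim\int_0^t\mu(x)\,dx.
\]
Both assertions follow by compactness of $\bdy D$.
\end{proof}

\section{Geometric preliminaries}\label{S:geom}
Throughout this section, $D\subset\C^m$, $m\geq2$, is a bounded strongly pseudoconvex domain with
$\smoo^\infty$-smooth boundary. We write $S:=\bdy D$ and denote its surface measure by $\sigma$. Recall that $S$
is connected. For $z\in\Dbar$, $\pi(z)$ denotes a point of $S$ nearest to $z$.

\subsection{The non-isotropic geometry of the boundary}\label{SS:geom}
The material in this subsection is standard. We obtain a support function from:

\begin{result}[Forn{\ae}ss, {\cite[Theorem~9]{Fn}}]
There exist a holomorphic embedding $\iota$ of a neighbourhood $U$ of $\Dbar$ into some $\C^{m'}$ and a bounded
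strongly convex domain $W\subset\C^{m'}$ with $\smoo^\infty$-smooth boundary such that $\iota(D)\subset W$,
$\iota(U\setminus\Dbar)\cap\overline W=\emptyset$, and $\iota(U)$ is transverse to $\bdy W$.
\end{result}

Let $\rho_W$ be a smooth defining function for $W$ whose real Hessian is positive definite on $\overline W$. Then
$\rho:=\rho_W\circ\iota$ is a defining function for $D$. Set
$\Phi(z,\zeta):=\partial\rho_W(\iota(\zeta))\big(\iota(\zeta)-\iota(z)\big)$. This function is smooth on
$U\times S$ and holomorphic in $z$. (For the ball, we take $\rho=\|z\|^2-1$ and
$\Phi=1-\langle z,\zeta\rangle$.) By Taylor's theorem, for $(z,\zeta)\in\Dbar\times S$,
\begin{equation}\label{E:Phi}
  \re\Phi(z,\zeta)\gtrsim\delta_D(z)+\|z-\zeta\|^2,\qquad
  \Phi(z,\zeta)=\partial\rho(\zeta)(\zeta-z)+O(\|z-\zeta\|^2).
\end{equation}
For $z,z'\in\Dbar$, define
\[
  d(z,z'):=\big(|\partial\rho(z)(z-z')|+|\partial\rho(z')(z-z')|+\|z-z'\|^2\big)^{1/2}.
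\]
As $\partial\rho$ is Lipschitz, omitting either of the first two terms changes $d$ by a bounded factor, and
$d(z,z'')\lesssim d(z,z')+d(z',z'')$. From \eqref{E:Phi} and $d(z,\pi(z))^2\lesssim\delta_D(z)$ we get
\begin{equation}\label{E:d}
  |\Phi(z,\zeta)|^{1/2}\asymp d(z,\zeta)\asymp\delta_D(z)^{1/2}+d(\pi(z),\zeta)
  \quad\forall(z,\zeta)\in\Dbar\times S.
\end{equation}

For $z\in S$, let $H_z:=\ker\partial\rho(z)\subset\C^m=\R^{2m}$. Let $X_1(z),\dots,X_{2m}(z)$ be the orthogonal
projections onto $H_z$ of the standard basis vectors of $\R^{2m}$, and let $X_0(z)$ be $i$ times the outer unit
normal. These are smooth real vector fields that span the tangent bundle of $S$. For
$y=(u,u_0)\in H_z\times\R$, where $u=(u_1,\dots,u_{2m})$, put
\[
  |y|:=\|u\|+|u_0|^{1/2},\qquad\Delta_ry:=(ru,r^2u_0),\qquad
  E_z(y):=\exp\Big(\sum\nolimits_{a=0}^{2m}u_aX_a\Big)z,
\]
where $\exp$ denotes the time-one flow. Then $E_z(y)=z+u+u_0X_0(z)+O(\|u\|^2+u_0^2)$. So, there is a $c_0>0$
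such that, for each $z\in S$, $E_z$ maps a neighbourhood of $\{|y|\leq c_0\}$ diffeomorphically into $S$, with
Jacobian $\mathcal{J}(z,y)\asymp1$, and
\begin{equation}\label{E:chart}
  d(z,E_z(y))\asymp|y|\ \text{ if }|y|\leq c_0,\qquad
  d(z,\zeta)\gtrsim1\ \text{ if }\zeta\in S\setminus E_z(\{|y|\leq c_0\}).
\end{equation}
We record two consequences.
\begin{itemize}[leftmargin=30pt]
  \item[(G1)] For $0<r\leq1$, a $d$-ball in $S$ of radius $r$ has measure $\asymp r^{2m}$. Hence, a set
  $\{\zeta_\alpha\}\subset S$ that is $r$-separated for $d$ has $O(t^{2m})$ points in any $d$-ball of radius
  $tr$, $t\geq1$. In particular, $\sum_\alpha(1+d(z,\zeta_\alpha)/r)^{-2m-1}\lesssim1$ for all $z\in S$.
  \item[(G2)] Any $z,\zeta\in S$ are joined by a smooth path $\gamma:[0,1]\lrarw S$ such that
  $d(\gamma(t),z)\lesssim d(z,\zeta)$ and $\gamma'=\sum_a\gamma_aX_a(\gamma)$, where
  $|\gamma_0|\lesssim d(z,\zeta)^2$ and $|\gamma_a|\lesssim d(z,\zeta)$ for $a\geq1$.
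\end{itemize}
In (G2), take $\gamma(t)=E_z(ty)$ if $\zeta=E_z(y)$ with $|y|\leq c_0$, and a shortest Riemannian geodesic of $S$
otherwise.
\smallskip

For $0<r\leq1$, write $Z_{r,0}:=r^2X_0$ and $Z_{r,a}:=rX_a$ for $a\geq1$. If $I=(a_1,\dots,a_i)$ is a word, of
length $|I|=i$, then $Z_r^I:=Z_{r,a_1}\cdots Z_{r,a_i}$. For a smooth map $g: S\lrarw\C^N$, define the functions
\[
  [g]_{r,i}(z):=\max_{|I|=i}\|Z_r^Ig(z)\|,\qquad|g|_{r,i}(z):=\max_{0\leq j\leq i}[g]_{r,j}(z).
\]
We shall often use the following facts, in which $N$ plays no role:
\begin{equation}\label{E:scale}
  [g]_{r/L,i}\leq L^{-i}[g]_{r,i}\quad(L\geq1),\qquad
  |\langle g_1,g_2\rangle|_{r,i}\leq2^i|g_1|_{r,i}\,|g_2|_{r,i}.
\end{equation}

\subsection{Essential propositions}\label{SS:essential}
Fix an integer $s\geq1$ and set
\[
  K:=2s+2,\qquad l:=K^2,\qquad M:=l+2s+m+1.
\]

\begin{definition}
Let $A\geq1$ and $0<r\leq\tau\leq1$. A positive function $h\in\smoo^\infty(S)$ is \emph{$A$-tempered at
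scale $r$} if
\[
  h(z)\leq A\big(1+d(z,\zeta)/r\big)^sh(\zeta)\quad\forall z,\zeta\in S.
\]
It is \emph{$(A,r,\tau)$-admissible} if, furthermore, $[h]_{r,i}\leq A\tau^ih$ on $S$ for $0\leq i\leq l$.
\end{definition}

A function that is $A$-tempered at one scale is so at all smaller scales. Until the end of the proof of
Proposition~\ref{P:step}, \textbf{implied constants depend only on $D$, $s$ and $A$}. It is essential that they
do not depend on $r$, on $\tau$, or on the dimension of any target space.

\begin{lemma}\label{L:interp}
Let $h$ be $A$-tempered at scale $r$, let $g\in\smoo^\infty(S)$, and let $R\geq1$. If $|g|\leq h$ and
$|g|_{r,l}\leq R^lh$, then $|g|_{r,i}\lesssim R^ih$ for $0\leq i\leq l$.
\end{lemma}

\begin{proof}
We may assume that $g\not\equiv0$. Let $b_i:=\sup_S(|g|_{r,i}/h)$, a positive non-decreasing sequence. In time
at most $1$, the flow of $Z_{r,a}$ moves points by $d$-distance $O(r)$, and so changes $h$ by a bounded factor.
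Taylor's formula for $Z_r^Ig$, $|I|\leq i-1$, along these flows gives $b_i\lesssim t^{-1}b_{i-1}+tb_{i+1}$ for
$0<t\leq1$ and $0<i<l$. Taking $t=(b_{i-1}/b_{i+1})^{1/2}$, we get $b_i^2\leq Cb_{i-1}b_{i+1}$. Thus the
sequence $C^{i^2/2}b_i$ is logarithmically convex, and $b_i\lesssim b_0^{1-i/l}b_l^{i/l}\leq R^i$.
\end{proof}

For $\zeta\in S$ and $0<r\leq1$, we define the peak function
\[
  p_{r,\zeta}(z):=\big(1+\Phi(z,\zeta)/r^2\big)^{-M},
\]
which is holomorphic near $\Dbar$. If $G$ is a map that is holomorphic near $\Dbar$, with $i$-th derivative
$G^{(i)}$, then we write
\[
  \Nr_rG(z):=\max_{0\leq i\leq s}r^{2i}\|G^{(i)}(z)\|
  +\sup_{v\neq0}\frac{\|G'(z)v\|}{r^{-1}\|v\|+r^{-2}|\partial\rho(z)v|},\quad z\in\Dbar.
\]

\begin{lemma}\label{L:peak}
Each of the following is $\lesssim(1+d(z,\zeta)/r)^{-2M}$: the quantity $|p_{r,\zeta}|_{r,l}(z)$ for $z\in S$;
the same quantity with the vector fields acting on the variable $\zeta$; and $\Nr_rp_{r,\zeta}(z)$ for
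$z\in\Dbar$.
\end{lemma}

\begin{proof}
As $\re\Phi\geq0$, \eqref{E:d} gives $|1+\Phi/r^2|\asymp(1+d/r)^2$. Let $a\geq1$. By \eqref{E:Phi}, $X_a\Phi$
vanishes on the diagonal of $S\times S$, whichever variable $X_a$ acts on. So $|X_a\Phi|\lesssim d$. Every other
non-empty word carries a factor $r^2$. Therefore
\begin{equation}\label{E:ZPhi}
  |Z_r^I(\Phi/r^2)|\lesssim1+d/r\quad\text{for }1\leq|I|\leq l.
\end{equation}
Also, the $z$-derivatives of $\Phi$ are bounded on $\Dbar\times S$, and
$|\partial_z\Phi(z,\zeta)v|\lesssim|\partial\rho(z)v|+d(z,\zeta)\|v\|$. The lemma now follows from the chain
rule.
\end{proof}

Our first proposition writes an admissible function, up to a very small error, as a positive superposition of
the functions $|p_{r,\zeta}|^2$. Define
\[
  T_rc(z):=r^{-2m}\int_S|p_{r,\zeta}(z)|^2c(\zeta)\,d\sigma(\zeta),\quad z\in S.
\]

\begin{proposition}\label{P:inverse}
There exists $\tau_0=\tau_0(D,s,A)\in(0,1)$ with the following property. If $r\leq\tau\leq\tau_0$ and $h$ is
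$(A,r,\tau)$-admissible, then there is a positive $c\in\smoo^\infty(S)$ such that $c\asymp h$ and
$|T_rc-h|\lesssim\tau^Kh$.
\end{proposition}

\begin{proof}
\textbf{Step~1.} \emph{An expansion of $T_r$.} We claim that there are real functions
$a_{i,I}\in\smoo^\infty(S)$, depending only on $D$ and $s$, with $a_0:=a_{0,\emptyset}>0$, such that
\begin{equation}\label{E:expansion}
  \Big|T_rc-\sum_{i<K,\ |I|<K}r^ia_{i,I}Z_r^Ic\Big|\lesssim\tau^Kh
  \quad\text{whenever }[c]_{r,j}\lesssim\tau^jh\text{ for }0\leq j\leq K.
\end{equation}
Fix $z\in S$. By \eqref{E:chart} and temperedness, the complement of $E_z(\{|y|\leq c_0\})$ contributes
$O(r^{4M-2m-s}h(z))=O(r^Kh(z))$ to $T_rc(z)$. On substituting $\zeta=E_z(\Delta_ry)$, the remaining part becomes
\[
  \int_{|y|\leq c_0/r}\Gamma(z,r,y)\,c(E_z(\Delta_ry))\,dy,\qquad
  \Gamma:=\frac{\mathcal{J}(z,\Delta_ry)}{|1+\widetilde\Phi|^{2M}},\qquad
  \widetilde\Phi:=\frac{\Phi(z,E_z(\Delta_ry))}{r^2}.
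\]
By \eqref{E:Phi}, the numerator of $\widetilde\Phi$ and its $r$-derivative vanish at $r=0$. So $\widetilde\Phi$
is smooth up to $r=0$. Write $y=\Delta_{|y|}\hat y$ with $|\hat y|=1$. Then
$\Phi(z,E_z(\Delta_t\hat y))=t^2g(t)$ for $0\leq t\leq c_0$, where each derivative of $g$ is bounded uniformly
in $z$ and $\hat y$, and $\widetilde\Phi=|y|^2g(r|y|)$. Thus, for $0\leq r|y|\leq c_0$, we have
$|\partial_r^i\widetilde\Phi|\lesssim|y|^{2+i}$ and, similarly,
$|\partial_r^i(\mathcal{J}(z,\Delta_ry))|\lesssim|y|^i$. In the same range,
$|1+\widetilde\Phi|\asymp(1+|y|)^2$ by \eqref{E:d} and \eqref{E:chart}. Hence
\begin{equation}\label{E:kernel}
  |\partial_r^i\Gamma(z,r,y)|\lesssim(1+|y|)^{i-4M}\quad\text{for }0\leq i\leq K,\ \ 0\leq r|y|\leq c_0.
\end{equation}
If we trivialise $H$ locally by a smooth orthonormal frame, the same reasoning gives such bounds for each
$z$-derivative of $\partial_r^i\Gamma$. Put $\Gamma_i(z,y):=\partial_r^i\Gamma(z,0,y)/i!$. By Taylor's theorem,
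\[
  \Gamma(z,r,y)=\sum_{i<K}r^i\Gamma_i(z,y)+O\big(r^K(1+|y|)^{K-4M}\big).
\]
Next, $t\mapsto E_z(t\Delta_ry)$, $0\leq t\leq1$, is an integral curve of $\sum_au_aZ_{r,a}$, and on this curve
$h\lesssim(1+|y|)^sh(z)$. Writing $y^I:=u_{a_1}\cdots u_{a_i}$ for $I=(a_1,\dots,a_i)$, Taylor's theorem along
the curve gives
\[
  c(E_z(\Delta_ry))=\sum_{|I|<K}\frac{y^I}{|I|!}Z_r^Ic(z)+O\big(\tau^K(1+|y|)^{2K+s}h(z)\big).
\]
So, the integrand differs from the product of the last two sums by $O(\tau^K(1+|y|)^{3K+s-4M}h(z))$. The set
$\{|y|\leq t\}$ has measure $\asymp t^{2m}$, and $4M-3K-s-2m\geq K$. Thus this error has integral
$O(\tau^Kh(z))$, while the integral of the product of the two sums over $\{|y|>c_0/r\}$ is $O(r^Kh(z))$. This
proves \eqref{E:expansion} with
\[
  a_{i,I}(z):=\frac1{|I|!}\int_{H_z\times\R}\Gamma_i(z,y)\,y^I\,dy.
\]
These functions are smooth by the observation following \eqref{E:kernel}, and $a_0>0$ because $\Gamma_0>0$.
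\smallskip

\noindent\textbf{Step~2.} \emph{Inverting the expansion.} Let $\mathcal{A}_j$ be the class of finite sums of
operators $r^ia\,Z_r^I$ with $i\geq 0$ and $i+|I|\geq j$, where $a\in\smoo^\infty(S;\R)$ is independent of $r$.
By the Leibniz rule, $\mathcal{A}_j\mathcal{A}_{j'}\subset\mathcal{A}_{j+j'}$, since a field that falls on a
coefficient produces a factor $r$ or $r^2$. If $P\in\mathcal{A}_j$ involves only words of length at most $l$,
then $|Ph|\lesssim\tau^jh$, because $r\leq\tau$ and $h$ is admissible.

The sum in \eqref{E:expansion} equals $a_0(c-Pc)$, where $P\in\mathcal{A}_1$ involves only words of length at
most $K-1$. Define
\[
  c:=\sum_{j=0}^{K-1}P^j(h/a_0).
\]
As $(K-1)^2+K\leq l$, we have $[c]_{r,j}\lesssim\tau^jh$ for $j\leq K$, and $|c-h/a_0|\lesssim\tau h$. So $c$ is
positive and $c\asymp h$ if $\tau_0$ is small. Finally, $a_0(c-Pc)=h-a_0P^K(h/a_0)=h+O(\tau^Kh)$, since
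$K(K-1)\leq l$. Now apply \eqref{E:expansion}.
\end{proof}

The next proposition is one step of our iteration.

\begin{proposition}\label{P:step}
For each $\tau\in(0,\tau_0]$ there is an integer $N=N(D,s,\tau)$ with the following property. Let
$r\leq\tau$, let $h$ be $(A,r,\tau)$-admissible, and let $F: S\lrarw\C^N$ be a smooth map with
$[F]_{r,l}\leq\tau^Kh^{1/2}$. Then there is a $\C^N$-valued map $G$, holomorphic near $\Dbar$, such that
\begin{align}
  \big|\,\|F+G\|^2-\|F\|^2-h\,\big|&\lesssim\tau^Kh&&\text{on }S,\label{E:step1}\\
  \big|\,\|F+G\|^2-\|F\|^2\,\big|_{r,l}&\lesssim h&&\text{on }S,\label{E:step2}\\
  |G|_{r,l}&\lesssim h^{1/2}&&\text{on }S,\label{E:step3}\\
  \Nr_rG&\lesssim(h\circ\pi)^{1/2}\,(1+\delta_D/r^2)^{-s}&&\text{on }\Dbar.\label{E:step4}
\end{align}
\end{proposition}

\begin{proof}
Write $\eta:=\tau^K$ and let $c$ be given by Proposition~\ref{P:inverse}.
\smallskip

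\noindent\textbf{Step~1.} \emph{Discretising $T_rc$.} Choose a maximal $r$-separated set
$\{\zeta_\alpha\}\subset S$ and a Borel partition $\{Q_\alpha\}$ of $S$ such that $d(\cdot,\zeta_\alpha)\leq r$
on $Q_\alpha$. Abbreviate
\[
  \langle z\rangle_\alpha:=1+d(z,\zeta_\alpha)/r.
\]
By (G1), there is an integer $\nu=\nu(D,\eta)$ such that each $Q_\alpha$ can be partitioned into Borel sets
$Q_{\alpha1},\dots,Q_{\alpha\nu}$, possibly empty, with $d(\cdot,\zeta_{\alpha\beta})\leq\eta r$ on
$Q_{\alpha\beta}$, for some points $\zeta_{\alpha\beta}\in S$ satisfying
$d(\zeta_{\alpha\beta},\zeta_\alpha)\leq r$. Define the $\C^\nu$-valued maps
\[
  g_\alpha:=\big(\sqrt{c_{\alpha\beta}}\;p_{r,\zeta_{\alpha\beta}}\big)_{1\leq\beta\leq\nu},
  \quad\text{where }c_{\alpha\beta}:=r^{-2m}\int_{Q_{\alpha\beta}}c\,d\sigma.
\]
We have $\sum_\beta c_{\alpha\beta}\lesssim h(\zeta_\alpha)$. So, Lemma~\ref{L:peak} gives, with constants
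independent of $\nu$,
\begin{align}
  |g_\alpha|_{r,l}(z)&\lesssim h(\zeta_\alpha)^{1/2}\langle z\rangle_\alpha^{-2M}
  \lesssim h(z)^{1/2}\langle z\rangle_\alpha^{s/2-2M}&&\forall z\in S,\label{E:g1}\\
  \Nr_rg_\alpha(z)&\lesssim h(\zeta_\alpha)^{1/2}\langle z\rangle_\alpha^{-2M}&&\forall z\in\Dbar.\label{E:g2}
\end{align}
If $\zeta\in Q_{\alpha\beta}$, then the velocity of the path from $\zeta_{\alpha\beta}$ to $\zeta$ given by (G2)
is a combination of the fields $Z_{r,a}$ with coefficients $O(\eta)$. Thus, by Lemma~\ref{L:peak},
$\big||p_{r,\zeta}(z)|^2-|p_{r,\zeta_{\alpha\beta}}(z)|^2\big|\lesssim\eta\langle z\rangle_\alpha^{-4M}$. We
integrate this against $r^{-2m}c\,d\sigma$ and sum. By Proposition~\ref{P:inverse} and (G1),
\begin{equation}\label{E:diag}
  \Big|\sum_\alpha\|g_\alpha(z)\|^2-h(z)\Big|
  \lesssim\eta h(z)+\eta h(z)\sum_\alpha\langle z\rangle_\alpha^{s-4M}\lesssim\eta h(z)\quad\forall z\in S.
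\end{equation}

\noindent\textbf{Step~2.} \emph{The choice of directions.} We choose, one after another, linear isometries
$U_\alpha:\C^\nu\lrarw\C^N$ such that the range of $U_\alpha$ is orthogonal to:
\begin{itemize}[leftmargin=25pt]
  \item the vectors $Z_r^IF(\zeta_\alpha)$, $0\leq|I|<l$;
  \item the range of each previously chosen $U_{\alpha'}$ for which
  $d(\zeta_\alpha,\zeta_{\alpha'})\leq r/\eta$.
\end{itemize}
By (G1), these vectors and ranges span a subspace of dimension at most $(2m+1)^l+C\nu\eta^{-2m}$, where
$C=C(D)$. The choice is therefore possible once $N$ exceeds this number by $\nu$. This determines $N$,
independently of $r$, $h$ and $F$. Define
\[
  G:=\sum\nolimits_\alpha U_\alpha g_\alpha .
\]
Then \eqref{E:step3} follows from \eqref{E:g1} and (G1). By \eqref{E:d}, the right-hand side of \eqref{E:g2} is
at most a constant times
$h(\pi(z))^{1/2}(1+\delta_D(z)/r^2)^{-s}\langle\pi(z)\rangle_\alpha^{5s/2-2M}$. Summing over $\alpha$ gives
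\eqref{E:step4}.

If $\alpha\neq\alpha'$ and the ranges of $U_\alpha$ and $U_{\alpha'}$ are not orthogonal, then
$d(\zeta_\alpha,\zeta_{\alpha'})>r/\eta$, whence
$1\lesssim\eta\langle z\rangle_\alpha\langle z\rangle_{\alpha'}$ for every $z\in S$. Thus
\begin{equation}\label{E:offdiag}
  \Big|\|G(z)\|^2-\sum_\alpha\|g_\alpha(z)\|^2\Big|
  \lesssim\eta\Big(\sum_\alpha\langle z\rangle_\alpha\|g_\alpha(z)\|\Big)^2\lesssim\eta h(z)
  \quad\forall z\in S.
\end{equation}

\noindent\textbf{Step~3.} \emph{The term $\langle F,G\rangle$.} Fix $\alpha$ and $z\in S$. Let $\gamma$ be the
path between $\zeta_\alpha$ and $z$ given by (G2). Its velocity is a combination of the fields $Z_{r,a}$ with
coefficients $O(\langle z\rangle_\alpha^2)$. Let $\mu_i$ be the maximum of $[U_\alpha^*F]_{r,i}$ on $\gamma$. By
the choice of $U_\alpha$, $Z_r^I(U_\alpha^*F)(\zeta_\alpha)=0$ whenever $|I|<l$. Integrating along $\gamma$, we
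get $\mu_i\lesssim\langle z\rangle_\alpha^2\,\mu_{i+1}$ for $i<l$. By our hypotheses on $F$ and $h$,
$\mu_l\lesssim\eta\langle z\rangle_\alpha^{s/2}h(z)^{1/2}$. Hence
\[
  |U_\alpha^*F|_{r,l}(z)\lesssim\eta\,\langle z\rangle_\alpha^{2l+s/2}h(z)^{1/2}.
\]
Since $\langle F,G\rangle=\sum_\alpha\langle U_\alpha^*F,g_\alpha\rangle$, it follows from \eqref{E:scale},
\eqref{E:g1} and (G1) that
\begin{equation}\label{E:cross}
  |\langle F,G\rangle|_{r,l}(z)\lesssim\eta h(z)\sum_\alpha\langle z\rangle_\alpha^{2l+s-2M}\lesssim\eta h(z).
\end{equation}
Now, $\|F+G\|^2-\|F\|^2=\|G\|^2+2\re\langle F,G\rangle$. So, \eqref{E:step1} follows from \eqref{E:diag},
\eqref{E:offdiag} and \eqref{E:cross}, while \eqref{E:step2} follows from \eqref{E:scale}, \eqref{E:step3} and
\eqref{E:cross}.
\end{proof}

We can now prove the result on which both Theorem~\ref{T:sharp}-$(b)$ and Theorem~\ref{T:Ck} rest.

\begin{proposition}\label{P:iteration}
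Let $A_0\geq1$. There exist constants $L\geq2$ and $C_*>0$ and an integer $N$, depending only on $D$, $s$ and
$A_0$, with the following property. Let $r_0\in(0,1]$ and $r_j:=r_0L^{-j}$. Suppose
$\phi_j\in\smoo^\infty(S)$ are positive functions such that, for every $j\geq0$,
\begin{equation}\label{E:hyp}
  \phi_j\text{ is $A_0$-tempered at scale }r_j,\qquad|\phi_j|_{r_j,l}\leq A_0\phi_j,\qquad
  \phi_j\leq A_0L^s\phi_{j+1}.
\end{equation}
Then there are $\C^N$-valued maps $G_j$, each holomorphic near $\Dbar$, such that, for every $j\geq0$,
\begin{align}
  \bigg|\,\Big\|\sum_{i<j}G_i\Big\|^2-\sum_{i<j}\phi_i\,\bigg|&\leq\phi_j/2&&\text{on }S,\label{E:it1}\\
  \Nr_{r_j}G_j&\leq C_*(\phi_j\circ\pi)^{1/2}(1+\delta_D/r_j^2)^{-s}&&\text{on }\Dbar.\label{E:it2}
\end{align}
\end{proposition}

\begin{proof}
Let $C_0$ be the constant of Lemma~\ref{L:interp} for $A_0$-tempered functions, and set $A:=3A_0+2C_0$. Let
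$\tau_0$ correspond to this $A$, and let $C_1\geq1$ be a constant with which \eqref{E:step1}--\eqref{E:step4}
hold. None of these numbers involves $L$. As $l-s/2>s+1$ and $l/2\geq s+1$, we can fix $L$ so large that
\begin{equation}\label{E:L}
  \tau:=L^{-1/2}\leq\tau_0,\qquad L\geq3A_0(A+C_1),\qquad
  2C_1\sum_{i\geq1}\big(A_0^{1/2}L^{s/2-l}\big)^i\leq L^{-s-1}.
\end{equation}
Note that $\tau^K=L^{-s-1}$. Let $N$ be the integer that Proposition~\ref{P:step} associates with $\tau$.

Write $F_j:=\sum_{i<j}G_i$ and $e_j:=\sum_{i<j}\phi_i-\|F_j\|^2$. We construct the maps inductively so that,
on $S$,
\begin{equation}\label{E:ind}
  |e_j|\leq\phi_j/2,\qquad|e_j|_{r_j,l}\leq L^{l/2}\phi_j,\qquad
  |G_i|_{r_{i+1},l}\leq C_1(2\phi_i)^{1/2}\ \ \forall i<j.
\end{equation}
For $j=0$ this is trivial, since $F_0=0$ and $e_0=0$. Assume \eqref{E:ind} for some $j$. Put $r:=r_{j+1}$, so
that $r\leq\tau$, and $h:=\phi_j+e_j$. Then $\phi_j/2\leq h\leq3\phi_j/2$, and so $h$ is $3A_0$-tempered at
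scale $r$. By Lemma~\ref{L:interp}, $|e_j|_{r_j,i}\leq C_0L^{i/2}\phi_j$ for $i\leq l$. Thus, by
\eqref{E:scale},
\[
  [h]_{r,i}\leq L^{-i}\big(A_0+C_0L^{i/2}\big)\phi_j\leq A\tau^ih\quad\text{for }0\leq i\leq l.
\]
Hence $h$ is $(A,r,\tau)$-admissible. Furthermore, by \eqref{E:scale}, \eqref{E:hyp} and \eqref{E:L},
\[
  [F_j]_{r,l}\leq\sum_{i<j}L^{-(j-i)l}C_1(2\phi_i)^{1/2}
  \leq2C_1h^{1/2}\sum_{i<j}\big(A_0^{1/2}L^{s/2-l}\big)^{j-i}\leq\tau^Kh^{1/2}.
\]
Let $G_j$ be the map given by Proposition~\ref{P:step} for the data $(r,h,F_j)$. Then
$e_{j+1}=h-(\|F_j+G_j\|^2-\|F_j\|^2)$. Since $h\leq\frac32A_0L^s\phi_{j+1}$, the estimates \eqref{E:step1},
\eqref{E:step2} and \eqref{E:L} give
\[
  |e_{j+1}|\leq C_1L^{-s-1}h\leq\phi_{j+1}/2,\qquad
  |e_{j+1}|_{r,l}\leq(A+C_1)h\leq L^{s+1}\phi_{j+1}\leq L^{l/2}\phi_{j+1}.
\]
The required bound on $|G_j|_{r,l}$ follows from \eqref{E:step3}. This completes the induction and proves
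\eqref{E:it1}. Finally, as $L$ is now fixed, \eqref{E:step4} implies \eqref{E:it2}.
\end{proof}

\section{The proof of Theorem~\ref{T:ext}}
If $m=1$, then $J_F=\|F'\|^2$ and Morrey's theorem applies. So let $m\geq2$; we may also assume that $p<\infty$.
Let $b$ be a H{\"o}lder barrier for $\Omega$, with exponent $\alpha$. By the maximum principle, $b<0$ on
$\Omega$. As $F$ is proper, $-\log(-b\circ F)$ is a plurisubharmonic exhaustion of $D$. Thus $D$ is
pseudoconvex. Let $\lambda$ and $\eta$ be as in Result~\ref{R:harrington}. Below, constants are independent of
the parameters $t,\eps\in(0,1)$.
\medskip

\noindent\textbf{Step~1.} \emph{A family of subsolutions.}
We treat separately the part of $J_F$ that lies near $\bdy D$, a familiar device in the study of the complex
Monge--Amp{\`e}re equation. Fix $p_1\in(1,p)$, set $a:=(1/p_1-1/p)/m$, and fix a ball $B\supset\Dbar$ with
centre $0$ and radius $R$. Let $g_t$ equal $J_F$ on $\{z\in D:\delta_D(z)\leq t\}$ and $0$ elsewhere in $B$.
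The latter set has measure $O(t)$, so $\|g_t\|_{L^{p_1}}\lesssim t^{ma}$ by H{\"o}lder's inequality.
Result~\ref{R:kolodziej} gives a plurisubharmonic function $v_t$ with $(dd^cv_t)^m=g_t\,\omega_m^m$ and
$0\leq-v_t\lesssim t^a$.

On $\{\delta_D>t\}$, the Cauchy estimates give $\|F'\|\leq C_1/t$, and $C_2t^{-\eta}\lambda\leq-R^2$ for a
suitable $C_2$. Define
\[
  V_t:=v_t+(C_1/t)^2\max\big\{\|z\|^2-R^2,\ C_2t^{-\eta}\lambda\big\}.
\]
This is a bounded plurisubharmonic function on $D$, and the maximum equals $\|z\|^2-R^2$ on the open set
$\{\delta_D>t\}$. By superadditivity of the Monge--Amp{\`e}re operator,
\begin{equation}\label{E:sub}
  (dd^cV_t)^m\geq J_F\,\omega_m^m\qquad\text{and}\qquad
  0\leq-V_t\lesssim t^a+t^{-2-\eta}\delta_D^{\,\eta}\quad\text{on }D.
\end{equation}

\noindent\textbf{Step~2.} \emph{The decay of $b\circ F$.}
Let $b_\eps$ be the convolution of $b$ with a standard radial mollifier of radius $\eps$. On
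$\{\delta_\Omega>\eps\}$, it is smooth and satisfies
\[
  0\leq b_\eps-b\lesssim\eps^\alpha,\qquad0\leq dd^cb_\eps\leq C_3\eps^{-2}\omega_n.
\]
As $F$ is proper, $D_\eps:=\{z\in D:\delta_\Omega(F(z))>2\eps\}$ is relatively compact in $D$. On
$D\setminus D_\eps$ we have $b\circ F\geq-C_4\eps^\alpha$. In particular,
$b_\eps\circ F+C_4\eps^\alpha\geq0$ on $\bdy D_\eps$. On $D_\eps$, by \eqref{E:sub},
\[
  \big(dd^c(b_\eps\circ F)\big)^m\leq(C_3\eps^{-2})^mJ_F\,\omega_m^m\leq\big(dd^c(C_3\eps^{-2}V_t)\big)^m.
\]
By Result~\ref{R:comparison}, $b_\eps\circ F+C_4\eps^\alpha\geq C_3\eps^{-2}V_t$ on $D_\eps$. Consequently, for
all $z\in D$,
\[
  -b(F(z))\lesssim\eps^\alpha+\eps^{-2}\big(t^a+t^{-2-\eta}\delta_D(z)^\eta\big).
\]
Given $z$ with $\delta_D(z)<1$, take $t=\delta_D(z)^{\eta/(2+\eta+a)}$ and $\eps=t^{a/(2+\alpha)}$. We obtain
$-b(F(z))\lesssim\delta_D(z)^\gamma$ for some $\gamma\in(0,1)$ that is independent of $z$.
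\medskip

\noindent\textbf{Step~3.} \emph{A bound for $\|F'\|$.}
Let $z$ be as above, let $v$ be a unit vector, and set $f(\zeta):=F(z+\zeta\delta_D(z)v/2)$ for $|\zeta|\leq1$.
The function $b\circ f-\|f\|^2$ is subharmonic and $b<0$. By Parseval's identity and the sub-mean-value
inequality,
\[
  \|f'(0)\|^2\leq\frac1{2\pi}\int_0^{2\pi}\|f(e^{i\theta})\|^2d\theta-\|f(0)\|^2\leq-b(F(z)).
\]
Hence $\|F'(z)\|\lesssim\delta_D(z)^{\gamma/2-1}$. By Lemma~\ref{L:HL}, $F$ has a H{\"o}lder-continuous
extension to $\Dbar$. It maps $\bdy D$ into $\bdy\Omega$ because $F$ is proper. \qed

\section{The proof of Theorem~\ref{T:sharp}}

\begin{proof}[The proof of part~$(a)$]
Let $g:=\|F'\|$, which is plurisubharmonic. A domain with $\smoo^2$-smooth boundary satisfies a uniform
interior-ball condition. So, each $z$ near $\bdy D$ is the centre of a polydisc in $D$ that has radius
$\asymp\delta_D(z)$ in the complex normal direction and radii $\asymp\delta_D(z)^{1/2}$ in the other $m-1$
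directions. We may take its volume to be $c\,\delta_D(z)^{m+1}$. By the sub-mean-value inequality,
\[
  g(z)\leq\mu(\delta_D(z)),\quad\text{where }\mu(t):=\frac1{ct^{m+1}}\int_0^{ct^{m+1}}g^*(x)\,dx.
\]
The function $\mu$ is non-increasing. By Fubini's theorem, $\int_0^\infty\mu(t)\,dt$ is a constant multiple of
$\int_0^\infty x^{1/(m+1)}g^*(x)\,dx/x$. If $g\in L^{2p}(D)$, then $\mu(t)\lesssim t^{-(m+1)/(2p)}$ by
H{\"o}lder's inequality. Both assertions now follow from Lemma~\ref{L:HL}.
\end{proof}

\begin{proof}[The proof of part~$(b)$]
We use the notation of Section~\ref{S:geom} with
\[
  q:=k+1,\qquad s:=4q+1.
\]
Write $w(z):=\Phi(z,\xi)$ and $R(z):=d(z,\xi)$. Then $|w|\asymp R^2$ on $\Dbar$, and $\re w>0$ on
$\Dbar\setminus\{\xi\}$.
\medskip

\noindent\textbf{Step~1.} \emph{The discontinuous components.}
Let $B:=256(1+4^q)$. For $0<r\leq1$, define on $\Dbar$
\[
  W_r:=\big(|w|^{2q}+r^{4q}\big)^{1/(2q)},\qquad\chi_r:=(r^2/W_r)^{2q},\qquad x_r:=\Lambda-\log W_r,
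\]
where the constant $\Lambda$ is so large that $x_1\geq B$ on $\Dbar$. Then
\begin{equation}\label{E:sizes}
  W_r\asymp(r+R)^2,\qquad\chi_r\asymp(1+R/r)^{-4q},\qquad x_r\asymp\ell(r+R).
\end{equation}
On $\Dbar\setminus\{\xi\}$, let $\lambda=x+iy:=\Lambda-\log w$. We use principal branches throughout, so that
$|y|<2$ and $x\geq x_r\geq B$. Define
\[
  f:=\big(\lambda^{i},\ \lambda^{-i},\ \sqrt B\,\lambda^{-1/2}\big).
\]
As $z\to\xi$ along a curve, $\arg\lambda\to0$ while $\log|\lambda|$ tends continuously to $+\infty$. So
$\lambda^i=e^{-\arg\lambda}e^{i\log|\lambda|}$ has no limit along the curve. On the other hand,
\[
  \|f\|^2=2+\frac Bx+\psi,\quad\text{where }
  \psi:=2\big(\cosh(2\arg\lambda)-1\big)-B\Big(\frac1x-\frac1{|\lambda|}\Big).
\]
Since $|\arg\lambda|\leq2/x$ and $x\geq B$, $\psi$ is the difference of a term in $[0,32/x^2]$ and a term in
$[0,2/x^2]$. Thus $|\psi|\leq32/x^2$. Moreover, $\psi=\psi_1(y/x)+(B/x)\psi_2(y/x)$, where $\psi_1$ and $\psi_2$
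are smooth and vanish to second order at $0$. Hence each partial derivative of $\psi$ with respect to $(x,y)$ is
also $O(x^{-2})$. In particular, $u_0:=\|f\|^2-2$ extends continuously to $\Dbar$ with $u_0(\xi)=0$.
\medskip

\noindent\textbf{Step~2.} \emph{A decomposition into positive pieces.}
Fix a smooth function $\theta$ with $\theta=0$ on $[0,1]$, $\theta=1$ on $[2,\infty)$ and $|\theta'|\leq2$. For
$0<r\leq1$, define the following smooth functions on $S$:
\[
  u_r:=\frac B{x_r}+\theta\Big(\frac{|w|}{r^2}\Big)\psi,\qquad
  \varphi_r:=r\frac{\partial u_r}{\partial r}
  =\frac{2B\chi_r}{x_r^2}-\frac{2|w|}{r^2}\,\theta'\Big(\frac{|w|}{r^2}\Big)\psi.
\]
Note that $u_r\to u_0$ pointwise on $S$ as $r\to0$. The last term of $\varphi_r$ is at most $256/x_r^2$ in
modulus, and is supported where $r^2\leq|w|\leq2r^2$. There, $\chi_r\geq(1+4^q)^{-1}$. By our choice of $B$,
\begin{equation}\label{E:phi-size}
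  B\chi_r/x_r^2\leq\varphi_r\leq3B\chi_r/x_r^2.
\end{equation}
We claim that, for $0<r'\leq r\leq1$ and $z,\zeta\in S$, with constants independent of $r$ and $r'$,
\begin{equation}\label{E:phi-props}
  \varphi_r(z)\lesssim\big(1+d(z,\zeta)/r\big)^s\varphi_r(\zeta),\qquad
  |\varphi_r|_{r,l}\lesssim\varphi_r,\qquad\varphi_r\lesssim(r/r')^s\varphi_{r'}.
\end{equation}
To see this, let $t:=1+d(z,\zeta)/r$. By \eqref{E:sizes}, $t^{-2}\lesssim W_r(\zeta)/W_r(z)\lesssim t^2$. So
$\chi_r(z)/\chi_r(\zeta)\lesssim t^{4q}$ and $x_r(\zeta)/x_r(z)\lesssim1+\log t\lesssim t^{1/2}$. In view of
\eqref{E:phi-size}, this gives the first estimate. The third follows in the same way from
$1\leq W_r/W_{r'}\leq(r/r')^2$. For the second, let $V:=1+|w/r^2|^{2q}$. By \eqref{E:ZPhi},
$|V|_{r,l}\lesssim V$. Since $\chi_r=1/V$ and $x_r+(\log V)/(2q)$ is constant on $S$, we get
$|\chi_r/x_r^2|_{r,l}\lesssim\chi_r/x_r^2$. Where $r^2\leq|w|\leq2r^2$, \eqref{E:ZPhi} shows that $Z_r^I\lambda$
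and $Z_r^I(|w|/r^2)$ are bounded for $1\leq|I|\leq l$. So, by Step~1, the last term of $\varphi_r$ and its
derivatives $Z_r^I$, $|I|\leq l$, are $O(x^{-2})=O(\chi_r/x_r^2)$ on that set. This proves \eqref{E:phi-props}.

Fix $\kappa>0$ so small that $\phi_0:=1-\kappa^2(\|z\|^2+2+u_1)$ is positive on $S$. Given $L\geq2$, put
$r_j:=L^{-j}$ and
\[
  \phi_j:=\kappa^2\int_{r_j}^{r_{j-1}}\varphi_r\,\frac{dr}r,\quad j\geq1.
\]
Integrating \eqref{E:phi-props} shows that \eqref{E:hyp} holds for all $j\geq1$ with a constant $A_0$ that is
\textbf{independent of $L$}. After enlarging $A_0$, the same is true for $j=0$, because $\phi_0$ does not depend
on $L$ and $\phi_1\geq\kappa^2\int_{1/2}^1\varphi_r\,dr/r$. We now let $L$ and $N$ be the numbers that
Proposition~\ref{P:iteration} associates with $A_0$, and let $G_j$ be the resulting maps. From here on, constants
may depend on $L$. By construction,
\[
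  \sum_{j\geq0}\phi_j=\phi:=1-\kappa^2(\|z\|^2+2+u_0)\quad\text{pointwise on }S.
\]
In particular, $\phi_j\to0$ pointwise. Writing $F_j:=\sum_{i<j}G_i$, we get from \eqref{E:it1} that
\begin{equation}\label{E:limit}
  \lim_{j\to\infty}\|F_j(z)\|^2=\phi(z)\quad\text{for every }z\in S,\text{ including }z=\xi.
\end{equation}

\noindent\textbf{Step~3.} \emph{The map $F$ and its derivative.}
By \eqref{E:sizes} and \eqref{E:phi-size}, $\phi_j^{1/2}\lesssim(1+R/r_j)^{-2q}/\ell(r_j+R)$ on $S$. By
\eqref{E:d}, $R(z)\asymp\delta_D(z)^{1/2}+R(\pi(z))$. So, \eqref{E:it2} gives
\begin{equation}\label{E:Gj}
  \Nr_{r_j}G_j\lesssim\eps_j:=\frac{(1+R/r_j)^{-2q}}{\ell(r_j+R)}\quad\text{on }\Dbar.
\end{equation}
Thus $\|G_j^{(i)}\|\lesssim r_j^{2q-2i}R^{-2q}$ for $0\leq i\leq k$. As $q>k$, the series $G:=\sum_jG_j$
converges, with its derivatives of order at most $k$, uniformly on compact subsets of $\Dbar\setminus\{\xi\}$.
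Define
\[
  F(z):=\big(\kappa z,\ \kappa f(z),\ G(z)\big)\in\C^n,\qquad n:=m+3+N.
\]
This is an injective holomorphic immersion of $D$. It satisfies $(i)$ and, by Step~1, $(ii)$.

Fix $z\in\Dbar\setminus\{\xi\}$ and write $R=R(z)$. If $r_j\leq R$, then
$\eps_j(z)\lesssim(r_j/R)^{2q}/\ell(R)$. If $r_j>R$, then
$\eps_j(z)\lesssim1/\ell(r_j)\lesssim(r_j/R)^{1/2}/\ell(R)$. Summing geometric series, we get
\begin{equation}\label{E:sums}
  \sum_{r_j\leq R}\frac{\eps_j(z)}{r_j^a}\lesssim\frac1{R^a\ell(R)}\ \ (a=0,1,2),\qquad
  \sum_{r_j>R}\frac1{r_j^a\,\ell(r_j)}\lesssim\frac1{R^a\ell(R)}\ \ (a=1,2).
\end{equation}
Also, $\|df/dw\|\lesssim1/(|w||\lambda|)\asymp1/(R^2\ell(R))$ and
$|w'(z)v|\lesssim R\|v\|+|\partial\rho(z)v|$. Combining these facts with \eqref{E:Gj}, we obtain
\begin{equation}\label{E:main-est}
  \|F'(z)v\|\lesssim\frac1{\ell(R(z))}\left(\frac{\|v\|}{R(z)}+\frac{|\partial\rho(z)v|}{R(z)^2}\right)
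  \quad\forall z\in D,\ \forall v\in\C^m.
\end{equation}

By the definition of $d$, the set $\{z\in D: R(z)<t\}$ has volume $O(t^{2m+2})$. By \eqref{E:main-est},
$\|F'\|\lesssim1/(R^2\ell(R))$, which is a decreasing function of $R$. Therefore
$\|F'\|^*(t)\lesssim t^{-1/(m+1)}/\ell(t)$, and so $\|F'\|\in L^{m+1,\beta}(D)$ for every $\beta>1$. Next, choose
an orthonormal basis $v_1,\dots,v_m$ of $\C^m$ such that $\partial\rho(z)v_j=0$ for $j<m$. By Hadamard's
inequality and \eqref{E:main-est},
\[
  J_F(z)\leq\prod_{j=1}^m\|F'(z)v_j\|^2\lesssim R^{-2m-2}\,\ell(R)^{-2m}.
\]
The integral of the right-hand side over $\{2^{-j-1}\leq R<2^{-j}\}$ is $O(j^{-2m})$ for $j\geq1$. So
$J_F\in L^1(D)$, and $(iii)$ holds.
\medskip

\noindent\textbf{Step~4.} \emph{Properness.}
By \eqref{E:limit}, $\|F\|=1$ on $S\setminus\{\xi\}$. We must show that $\|F(z)\|\to1$ as $z\to\xi$. Let
$z\in\Dbar\setminus\{\xi\}$, write $R=R(z)$, and let $j=j(z)$ be the least index with $r_j\leq R$. Join $z$ to
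$\pi(z)$ by a segment, and $\pi(z)$ to $\xi$ by the path given by (G2). The resulting path $\gamma$ lies in
$\Dbar$ and satisfies
\[
  d(\gamma,\xi)\lesssim R,\qquad\int\|\gamma'\|\lesssim R,\qquad\int|\partial\rho(\gamma)\gamma'|\lesssim R^2.
\]
If $i<j$, then $\eps_i\lesssim1/\ell(r_i)$ on $\gamma$. Thus, by \eqref{E:Gj},
$\|G_i(z)-G_i(\xi)\|\lesssim R/(r_i\,\ell(r_i))$. By \eqref{E:sums},
\[
  \|G(z)-F_j(\xi)\|\leq\sum_{i<j}\|G_i(z)-G_i(\xi)\|+\sum_{i\geq j}\|G_i(z)\|\lesssim\frac1{\ell(R)}.
\]
As $z\to\xi$, the right-hand side tends to $0$ and $j(z)\to\infty$. So, by \eqref{E:limit},
$\|G(z)\|^2\to\phi(\xi)$. Since $u_0$ is continuous at $\xi$, it follows that $\|F(z)\|^2\to1$.

Hence $\|F\|^2$ extends continuously to $\Dbar$ and equals $1$ on $S$. It is strictly plurisubharmonic on $D$, so
$\|F\|<1$ there. Thus $F: D\lrarw\B^n$ is proper and, being an injective immersion, is an embedding.
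\end{proof}

\section{The proofs of Theorem~\ref{T:Ck} and Corollary~\ref{C:nonrational}}

\begin{proof}[The proof of Theorem~\ref{T:Ck}]
Let $L$ and $N$ be given by Proposition~\ref{P:iteration} with $s:=4k+1$ and $A_0:=1$. They depend only on $D$
and $k$. Given a positive function $\phi\in\smoo^\infty(S)$, there is a constant $C_\phi\geq1$ such that
\[
  \phi(z)\leq\big(1+C_\phi\|z-\zeta\|\big)\phi(\zeta)\quad\text{and}\quad[\phi]_{r,i}\leq C_\phi\,r\,\phi
\]
for all $z,\zeta\in S$, $0<r\leq1$ and $1\leq i\leq l$. Take $r_0:=1/C_\phi$ and
$\phi_j:=(1-L^{-s})L^{-sj}\phi$. Since $\|z-\zeta\|\leq d(z,\zeta)$, the conditions \eqref{E:hyp} hold, and
$\sum_j\phi_j=\phi$. By \eqref{E:it2}, the resulting maps satisfy
\[
  \max_{0\leq i\leq k}\,\sup_{\Dbar}\|G_j^{(i)}\|\leq C L^{2kj-sj/2}=CL^{-j/2},
\]
with $C$ independent of $j$. So $G:=\sum_jG_j$ converges in $\smoo^k(\Dbar;\C^N)$ and is holomorphic on $D$. By
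\eqref{E:it1}, $\|G\|^2=\phi$ on $S$.
\end{proof}

\begin{proof}[The proof of Corollary~\ref{C:nonrational}]
Choose $\kappa>0$ so small that $f(z):=\kappa(z,e^{z_1})$ satisfies $\|f\|<1$ on $\Dbar$. Let $G$ be given by
Theorem~\ref{T:Ck} for $\phi:=1-\|f\|^2$, and set $F:=(f,G)$ and $n:=m+1+N(D,k)$. Since its first $m$ components
are $\kappa z$, $F$ is a $\smoo^k$ embedding of $\Dbar$. The function $\|F\|^2$ is strictly plurisubharmonic on
$D$ and equals $1$ on $\bdy D$. So $F$ maps $D$ properly into $\B^n$, which proves $(a)$. One of the components
of $F$ is $\kappa e^{z_1}$, so $F$ is not rational. Taking $D=\B^m$, we obtain $(b)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Be} F.~Beatrous, \emph{Estimates for derivatives of holomorphic functions in pseudoconvex domains},
Math. Z. \textbf{191} (1986), 91--116.

\bibitem{BT} E.~Bedford and B.A.~Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math.
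\textbf{149} (1982), 1--40.

\bibitem{BM} G.~Bharali and R.~Masanta, \emph{On some connections between Kobayashi geometry and pluripotential
theory}, arXiv:2505.16949.

\bibitem{CD} D.W.~Catlin and J.P.~D'Angelo, \emph{A stabilization theorem for Hermitian forms and applications
to holomorphic mappings}, Math. Res. Lett. \textbf{3} (1996), 149--166.

\bibitem{Ch} M.~Charabati, \emph{H{\"o}lder regularity for solutions to complex Monge--Amp{\`e}re equations},
Ann. Polon. Math. \textbf{113} (2015), 109--127.

\bibitem{Do} A.~Dor, \emph{Proper holomorphic maps between balls in one co-dimension}, Ark. Mat. \textbf{28}
(1990), 49--100.

\bibitem{FS} G.B.~Folland and E.M.~Stein, \emph{Estimates for the $\overline\partial_b$ complex and analysis on
the Heisenberg group}, Comm. Pure Appl. Math. \textbf{27} (1974), 429--522.

\bibitem{Fn} J.E.~Forn{\ae}ss, \emph{Embedding strictly pseudoconvex domains in convex domains}, Amer. J. Math.
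\textbf{98} (1976), 529--569.

\bibitem{Fo86} F.~Forstneri{\v c}, \emph{Embedding strictly pseudoconvex domains into balls}, Trans. Amer. Math.
Soc. \textbf{295} (1986), 347--368.

\bibitem{Fo89} F.~Forstneri{\v c}, \emph{Extending proper holomorphic mappings of positive codimension}, Invent.
Math. \textbf{95} (1989), 31--61.

\bibitem{Ha} P.S.~Harrington, \emph{The order of plurisubharmonicity on pseudoconvex domains with Lipschitz
boundaries}, Math. Res. Lett. \textbf{15} (2008), 485--490.

\bibitem{HYY} T.~Hu, W.~Yin and P.~Yuan, \emph{Rigidity for proper holomorphic ball maps with degenerate CR Gauss
map}, arXiv:2610.06219.

\bibitem{HPS} K.~Huang, J.~Park, A.~Skenderi, J.A.~Srimurthy, R.~Wen and A.~Zimmer, \emph{Rigidity of proper
holomorphic maps between balls with H{\"o}lder boundary regularity}, arXiv:2602.05795.

\bibitem{Hu} X.~Huang, \emph{On a linearity problem for proper holomorphic maps between balls in complex spaces
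of different dimensions}, J. Differential Geom. \textbf{51} (1999), 13--33.

\bibitem{HJX} X.~Huang, S.~Ji and D.~Xu, \emph{Several results for holomorphic mappings from $\mathbf{B}^n$ into
$\mathbf{B}^N$}, Contemp. Math. \textbf{368} (2005), 267--292.

\bibitem{Ka} A.~K{\"a}ll{\'e}n, \emph{Isometric embedding of a smooth compact manifold with a metric of low
regularity}, Ark. Mat. \textbf{16} (1978), 29--50.

\bibitem{Ko96} S.~Ko{\l}odziej, \emph{Some sufficient conditions for solvability of the Dirichlet problem for
the complex Monge--Amp{\`e}re operator}, Ann. Polon. Math. \textbf{65} (1996), 11--21.

\bibitem{Ko98} S.~Ko{\l}odziej, \emph{The complex Monge--Amp{\`e}re equation}, Acta Math. \textbf{180} (1998),
69--117.

\bibitem{Lo} E.~L{\o}w, \emph{Embeddings and proper holomorphic maps of strictly pseudoconvex domains into
polydiscs and balls}, Math. Z. \textbf{190} (1985), 401--410.

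\bibitem{Na} J.~Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. (2) \textbf{60} (1954), 383--396.

\end{thebibliography}

\end{document}
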